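\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{ThmIntro}{Theorem}
\newtheorem*{CorA}{Corollary A}
\newtheorem*{CorB}{Corollary B}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{ex}[lemma]{Example}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{setup}[lemma]{Set-Up}
\newtheorem*{remIntro}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\XX}{\mathbf{X}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Bh}{\mathcal{B}}
\newcommand{\Lh}{\mathcal{L}}
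\newcommand{\Mh}{\mathcal{M}}
\newcommand{\Nh}{\mathcal{N}}
\newcommand{\Qh}{\mathcal{Q}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\anti}{\mathrm{anti}}

\begin{document}

\title{Non-vanishing of $p$-adic heights via the graph of Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We run a transcendence argument on the formal neighbourhood of the graph of Frobenius. It applies to the $p$-adic heights of any elliptic curve $E/\Q$ without complex multiplication, at any odd prime of good ordinary reduction. We show that the points orthogonal to a given point of infinite order form a group of rank at most one.

Over imaginary quadratic fields in which $p$ splits, this proves that the two-variable regulator of Mazur--Rubin is non-zero in signature $(1,1)$, and that the anticyclotomic height has the conjectured rank in signature $(2,1)$. Over $\Q$, the cyclotomic height is transcendental outside finitely many lines in $E(\Q)\otimes\Q$.
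\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $E/\Q$ be an elliptic curve and $p$ an odd prime of good ordinary reduction. On a subgroup of finite index in $E(\Q)$, and up to normalisation, the cyclotomic $p$-adic height is given by
\[ h_p(P)=\log\frac{\sigma_p(P)}{d(P)},\]
where $\sigma_p$ is the $p$-adic sigma function and $d(P)^2$ is the denominator of $x(P)$, see \cite{MST}. More generally, there is a height pairing for every $\Z_p$-extension of a number field \cite{Schneider,MT}. Its discriminant is the regulator in the $p$-adic Birch and Swinnerton-Dyer conjecture. There is no positivity, and it is a long-standing problem to show that such regulators do not vanish. Our main result bounds the vanishing that can occur on a curve without complex multiplication.

Let $K$ be $\Q$ or an imaginary quadratic field in which $p$ splits. We fix $K\subset\Q_p$ and write $\langle\ ,\ \rangle$ for the height pairing of the $\Z_p$-extension which is unramified outside this place, normalised as in Section~\ref{ssec:pairing}. For $K=\Q$ it is the cyclotomic pairing. Let $\LL\subset\Q_p$ be the $\Q$-vector space spanned by the non-zero algebraic numbers in $\Q_p$ and their logarithms. A number outside $\LL$ is transcendental, and in particular non-zero.

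\begin{ThmIntro}
Assume that $E$ does not have complex multiplication.
\begin{enumerate}
\item If $Q\in E(K)$ has infinite order, then the group
\[ \{P\in E(K) : \langle P,Q\rangle\in\LL\}\]
has rank at most $1$.
\item If $P_1,\dots,P_r\in E(K)$ are linearly independent and $r\geq2$, then the numbers $\langle P_i,P_j\rangle$ span a subspace of $\Q_p/\LL$ of $\Q$-dimension at least $r^2/4$.
\end{enumerate}
\end{ThmIntro}

For imaginary quadratic $K$, the \emph{signature} $(r^+,r^-)$ consists of the ranks of $E$ and of its twist by $K$ over $\Q$. The \emph{two-variable regulator} is the binary form
\[ R_p(E,K)=\det\bigl(u\langle\ ,\ \rangle_\cyc+v\langle\ ,\ \rangle_\anti\bigr)\in\Q_p[u,v]\]
built from the cyclotomic and the anticyclotomic pairing on $E(K)\otimes\Q$. The maximal non-degeneracy conjecture of Mazur--Rubin \cite{MR} predicts that $R_p(E,K)\neq0$ and that the anticyclotomic pairing has rank $2\min(r^+,r^-)$. For the latter, see also Bertolini--Darmon \cite{BD}. We settle the first prediction in signature $(1,1)$ and the second in signature $(2,1)$.

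\begin{CorA}
Let $E$ be as in the Theorem, and let $K$ run through the imaginary quadratic fields in which $p$ splits.
\begin{enumerate}
\item If the signature is $(1,1)$, then $R_p(E,K)\neq0$. The height pairing is non-degenerate for all but at most two $\Z_p$-extensions of $K$.
\item If $\min(r^+,r^-)=1$, then the anticyclotomic pairing has rank $2$, except possibly for a single field $K$. An exception has signature $(1,1)$.
\item If the signature is $(2,1)$, then the kernel of the anticyclotomic pairing is a line in $E(\Q)\otimes\Q_p$. No line arises from more than five fields.
\end{enumerate}
\end{CorA}

The lines in (3) are the \emph{shadow lines} of Mazur--Rubin. They were computed in examples in \cite{shadow}, where the required non-vanishing is checked numerically.

\begin{CorB}
Let $E$ be as in the Theorem, of rank $r\geq 1$ over $\Q$. Then $h_p(P)$ is transcendental for all $P\in E(\Q)\otimes\Q$ outside a union of at most $2^{r-1}$ lines.
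\end{CorB}

\begin{remIntro}
We do not prove Schneider's conjecture that the cyclotomic regulator itself is non-zero. In rank one, it says that $P$ is not orthogonal to itself. The Theorem leaves room for exactly one relation of this kind, see Remark~\ref{rem:limit}.
\end{remIntro}

We recall what was known. For curves over $\Q$ with complex multiplication, Bertrand \cite{Bertrand} proved that points of infinite order have non-zero height. The idea of studying heights and orthogonality through transcendence on extensions of $E$ by tori is due to him, see also \cite{Bertrand2}. Burungale--Disegni \cite{BuD} prove generic non-vanishing in families of CM abelian varieties, and Wuthrich \cite{Wuthrich} studies heights in families of elliptic curves. We know of no earlier non-degeneracy theorem that applies to a given non-CM curve at all split ordinary primes. The recent paper \cite{AKS} records the cyclotomic problem as open. The non-vanishing results of \cite{BSW} concern logarithms of points, not heights. OpenAI has announced proofs of the $p$-adic Schanuel conjecture and of a theorem on complex periods. In the form quoted in \cite{Shimizu,Xiang}, these do not cover $p$-adic heights, and we do not use them.

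\subsection*{A substitute for periods}
Our tool is a subgroup theorem in the style of Waldschmidt \cite{Wa}. Applied to a vanishing height pairing, the $p$-adic case of his theorem gives the bound $4$ in part (1) of the Theorem. This says nothing in the signatures $(1,1)$ and $(2,1)$. Two ingredients bring the bound down to $1$.
\begin{itemize}
\item Over the complex numbers, the estimates improve when the analytic subgroup contains periods. The $p$-adic exponential map has none. We use the graph of Frobenius instead. It is an abelian subvariety of the special fibre, and the formal subgroup that defines the height extends along it. Sections on this extension are counted by Riemann--Roch, as in the algebraisation arguments of Hartshorne \cite{Ha} and Bost \cite{Bost}. There are far fewer of them than there are power series.
\item On an extension of an abelian variety by a torus, heights grow only linearly in the toric directions, cf.~\cite{CL}. We exploit this also for non-split extensions, by giving the auxiliary section a larger degree in these directions.
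\end{itemize}
To pass from the subgroup theorem to linear relations between heights, we view the relations as those of a quiver with three vertices. This uses the description of $1$-motives by modules over path algebras with relations, as in Huber--Kalck \cite{HK}.

\subsection*{Structure of the paper}
Section~\ref{sec:background} describes the height pairing in terms of formal groups. The subgroup theorem is proved in Section~\ref{sec:subgroup}. In Section~\ref{sec:relations} we derive bounds for ranks and dimensions, and with them the Theorem.

The remaining sections contain the applications, to cyclotomic heights in Section~\ref{sec:cyc} and to imaginary quadratic fields in Section~\ref{sec:imag}. The appendix proves the zero estimate in the uniform version that we need.

\section{Background on extensions and heights}\label{sec:background}

This section recalls the construction of Mazur--Tate \cite{MT}, in a form that keeps track of what happens modulo $p^n$.

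\subsection{Conventions}
We fix an odd prime $p$ and an embedding $\Qbar\subset\Qbar_p$. We put
\[ k=\Qbar\cap\Q_p,\qquad \LL=k+\Q\cdot\log k^\times,\]
where $\log p=0$. Throughout, $E$ is an elliptic curve over $k$ with $\operatorname{End}(E_{\Qbar})=\Z$ and with good ordinary reduction over $\Q_p$.

A group and its smooth model over $\Z_p$ are denoted by the same letter $G$. We write $\bar G$ for the special fibre and $\hat G$ for the formal group. For a field $F\subset\Q_p$, the group $G^1(F)$ consists of the points of $G(F)$ which are integral and reduce to the identity.

Let $\pi$ be the Frobenius endomorphism of $\bar E$ and $\pi'$ its dual, so that $\pi\pi'=p$ and $\pi+\pi'=a_p\in\Z$. Let $\alpha\in\Z_p^\times$ be the unit root of $X^2-a_pX+p$. It lies in $k$. It has degree $2$ over $\Q$ because $a_p^2<4p$.

\subsection{Splitting the formal group}
Let $A=E^z$ with $z\geq1$, identified with its dual. By the Barsotti--Weil formula, the extensions of $A$ by $\Gm^t$ over a ring $R$ are classified by $A(R)^t$.

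\begin{defn}
An extension $G$ of $A$ by $\Gm^t$ over $k$ is \emph{admissible} if its class lies in $A^1(k)^t$.
\end{defn}

Such a $G$ has a model over $\Z_p$ with $\bar G=\bar A\times\Gm^t$. Let $A_n$ be the quotient of the abelian scheme $A$ by the connected part of $A[p^n]$. Multiplication by $p^n$ induces an \'etale isogeny $V_n\colon A_n\to A$. Modulo $p$, we identify $A\to A_n$ with $\pi^n$ and $V_n$ with $\pi'^n$. Put $G_n=G\times_AA_n$. The map $G_n\to G$ is \'etale, hence $\hat G_n=\hat G$. A \emph{retraction} is a homomorphism to the torus which is the identity on the torus.

\begin{lemma}\label{lem:chi}
Let $G$ be admissible.
\begin{enumerate}
\item Over $\Z/p^n$ there is a unique retraction $\chi_n\colon G_n\to\Gm^t$.
\item Over $\Z_p$ there is a unique retraction $\chi\colon\hat G\to\hat{\mathbb G}_m^t$. Modulo $p^n$ it is induced by $\chi_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
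The class of $G_n$ is the image of the class of $G$ under the dual of $V_n$. This dual is a composite of $n$ isogenies which reduce to $\pi$. Their differentials vanish modulo $p$. Hence each of them takes a point that is trivial modulo $p^j$, $j\geq1$, to a point that is trivial modulo $p^{j+1}$. So $G_n$ splits over $\Z/p^n$. The retraction is unique because an abelian scheme has no non-trivial homomorphism to $\Gm$.

By uniqueness the $\chi_n$ are compatible, and they define $\chi$ in the limit. It remains to see that every homomorphism $f\colon\hat E\to\hat{\mathbb G}_m$ over $\Z_p$ is trivial. Its reduction $\bar f$ commutes with Frobenius, which is $p$ on $\hat{\mathbb G}_m$. Thus $(p^2-a_pp+p)\bar f=0$, and so $\bar f=0$. Reduction is injective on homomorphisms of formal groups of finite height, hence $f=0$.
\end{proof}

In order to allow algebraic summands, we put $G^+=G\times\Ga^t$ and
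\[ \theta(g,w)=\chi(g)\exp(pw),\qquad \ell=\log\theta\colon (G^+)^1(\Q_p)\to\Q_p^t.\]
As $p$ is odd, $\exp(pw)$ is a polynomial modulo $p^n$. So the same formula defines a homomorphism $\theta_n\colon G_n^+=G_n\times\Ga^t\to\Gm^t$ over $\Z/p^n$.

\subsection{The pairing}\label{ssec:pairing}
For $P,Q\in E^1(k)$, let $G_Q$ be the extension of $E$ by $\Gm$ with class $Q$. Since $k$ is dense in $\Q_p$, there is $R\in G_Q^1(k)$ above $P$. It is unique up to an element of $k^\times$. Hence
\[ [P,Q]=\log\chi(R)\in\Q_p/\LL\]
is well defined. By its uniqueness, $\chi$ is compatible with products, pull-backs and push-outs of extensions, and so with Baer sums. Therefore $[\ ,\ ]$ is bi-additive. It extends to a $\Q$-bilinear pairing on
\[ V=E(k)\otimes\Q=E^1(k)\otimes\Q.\]
For $P,Q\in V^z$ we write $[P,Q]$ for the sum of the pairings of the coordinates.

\begin{lemma}\label{lem:lift}
Let $G$ be admissible with class $(Q_1,\dots,Q_t)$. Let $P\in A(k)$, and let $m\in\Q_p^t$ be such that $m_j$ represents $[P,Q_j]$ for all $j$. Then there are $n\geq1$ and $R\in(G^+)^1(k)$ above $nP$ with $\ell(R)=nm$.
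\end{lemma}
\begin{proof}
After multiplying $P$ and $m$ by an integer, we find $R_0\in G^1(k)$ above $P$. By the compatibilities above, $m-\log\chi(R_0)\in\LL^t$. Every element of $\LL$ has a positive multiple of the form $\log y+pw$ with $y\in\Gm^1(k)$ and $w\in\Ga^1(k)$. We correct a multiple of $R_0$ by these elements.
\end{proof}

Now let $E$ be defined over a number field $K\subset k$, and let $v_0$ be the place given by $K\subset\Q_p$. Let $\rho=(\rho_v)$ be a continuous character of the id\`ele class group with values in $\Q_p$, such that $E$ has good ordinary reduction wherever $\rho$ is ramified. Mazur and Tate \cite[\S\S1, 3]{MT} extend each $\rho_v$ canonically to a homomorphism $\psi_v\colon G_Q(K_v)\to\Q_p$ and define
\[ \langle P,Q\rangle_\rho=\sum_v\psi_v(R)\]
for any $R\in G_Q(K)$ above $P$. The sum is finite. We use the following properties of their construction.
\begin{itemize}
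\item If $v$ is infinite or $\rho_v$ is unramified, then $\psi_v$ takes values in $\Q\cdot\rho_v(K_v^\times)$.
\item If $Q\in E^1(K)$, then on $G_Q^1(\Q_p)$ the map $\psi_{v_0}$ is the composite of $\rho_{v_0}$ with a retraction of formal groups over $\Z_p$.
\item The pairing is symmetric, linear in $\rho$ and compatible with field automorphisms.
\end{itemize}
Other normalisations in the literature differ by non-zero rational factors, which play no role here.

\begin{lemma}\label{lem:compare}
Assume that $\rho$ is unramified outside $v_0$ and equal to $\log$ on the units at $v_0$. Then $\langle P,Q\rangle_\rho$ represents $[P,Q]$ for all $P,Q\in E(K)$.
\end{lemma}
\begin{proof}
We may assume that $P,Q\in E^1(K)$ and $R\in G_Q^1(K)$. Lemma~\ref{lem:chi} gives $\psi_{v_0}(R)=\log\chi(R)$. At infinite places $\rho_v=0$. If $v\neq v_0$ is finite, some power $v^h$ is a principal ideal $(b)$. The value of $\rho_v$ on a uniformiser is then $-h^{-1}\log b\in\LL$.
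\end{proof}

If $K$ is $\Q$ or imaginary quadratic, then its unit group is finite and there is exactly one such $\rho$. It defines the pairing $\langle\ ,\ \rangle$ of the introduction.

\section{A subgroup theorem}\label{sec:subgroup}

The following data are fixed for the whole section.

\begin{setup}\label{setup}
Let $G$ be an admissible extension of $A=E^z$ by $\Gm^t$. Let $\Gamma\subset(G^+)^1(k)$ be a finitely generated subgroup. We assume that the $\Q_p$-span of $\ell(\Gamma)$ has codimension $c\geq1$ in $\Q_p^t$.
\end{setup}

Let $G'$ be a quotient of $G_{\Qbar}$. If its abelian and toric parts have dimensions $z'$ and $t'$, and the image of $\Gamma$ under $G^+\to G\to G'$ has rank $x'$, we put
\[ n(G')=x'+2z'+t'.\]
This is the rank of the $1$-motive formed by $G'$ and the image of $\Gamma$.

\begin{thm}\label{thm:subgroup}
There is a non-zero quotient $G'$ of $G_{\Qbar}$ with
\[ \frac{n(G')}{\dim G'}\leq\frac{z+t}{c}.\]
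\end{thm}

The proof occupies the rest of the section. It takes place on the group
\[ \GG=G^+\times G^+,\qquad d=\dim\GG=2z+4t,\]
where $d$ is the dimension over $k$. The subspace
\[ W_0=\{(-pw,w)\}\subset\Lie\Gm^t\oplus\Lie\Ga^t\subset\Lie G^+\]
is killed by the differential of $\theta$. We put
\[ W=\{(\xi_1,\xi_2)\in\Lie\GG : \xi_2-\alpha\xi_1\in W_0\}.\]
This subspace is defined over $k$. We fix a $k$-basis $(\partial_i)$ of $W$ contained in $p$ times the Lie algebra of the model over $\Z_p$. For $\gamma\in\Gamma^2$, let
\[ \varphi_\gamma(\zeta)=\gamma+\exp\Bigl(\sum_i\zeta_i\partial_i\Bigr).\]
We have $p^j/j!\in p\Z_p$ for $j\geq1$. So in coordinates on $\hat\GG$, the components of $\varphi_\gamma$ lie in $p\Z_p[[\zeta]]$. The \emph{order along $W$} at $\gamma$ of a section $s$ of a line bundle is the order of $s\circ\varphi_\gamma$ at $\zeta=0$.

\subsection{The graph of Frobenius}
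As $\bar G$ is split, $\bar A$ is a subgroup of $\bar G^+$. Consider the abelian subvariety
\[ \Phi=\{(e,\pi e) : e\in\bar A\}\subset\bar\GG.\]
We put $q=d+1-z-c$.

\begin{prop}\label{prop:frob}
For every integer $U\geq2$ there is a closed subscheme $Y$ of the $\Z_p$-scheme $\GG$, supported on $\Phi$, such that the following holds for every line bundle $\Bh$ on $\GG$.
\begin{enumerate}
\item The $\Z_p$-module $H^0(Y,\Bh)$ has length at most $U^q\,h^0(\Phi,\Bh)$.
\item Let $s\in H^0(\GG,\Bh)$ vanish on $Y$, and trivialise $\Bh$ on $\hat\GG$. Then $s\circ\varphi_\gamma\in p^U\Z_p[[\zeta]]$ for all $\gamma\in\Gamma^2$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $J$ be the ideal sheaf of $\Phi$ in $\GG$. It contains $p$. Let $\Phi_U$ be the subscheme defined by $J^U$. It is a scheme over $\Z/p^U$.

\emph{Step 1: we extend $\theta(y)\theta(x)^{-\alpha}$ along $\Phi$.}
Choose an integer $a\equiv\alpha\bmod p^U$. The kernel of the ring homomorphism $\Z[\pi]\to\Z/p^U$, $\pi\mapsto\alpha$, contains $\pi'^U$. The ideal generated by $\pi'^U$ has index $p^U$, so it is the kernel. Hence
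\[ \pi-a=\pi'^U\nu\quad\text{for some }\nu\in\Z[\pi].\]
Let $\delta\colon\GG\to G^+$ be given by $\delta(x,y)=y-ax$. On $\Phi$ it is $e\mapsto V_U(\nu e)$. Therefore $\delta|_\Phi$ lifts to a homomorphism $\Phi\to\bar G_U^+$. Since $G_U^+\to G^+$ is \'etale, this lift extends uniquely to a lift $\tilde\delta\colon\Phi_U\to G_U^+$ of $\delta|_{\Phi_U}$. We define
\[ g=\theta_U\circ\tilde\delta\colon\Phi_U\to\Gm^t.\]
On $\Phi$ this is a homomorphism from an abelian variety to a torus, so $g|_\Phi=1$. On the completion of $\Phi_U$ at the origin, Lemma~\ref{lem:chi} gives
\begin{equation}\label{eq:g} g(x,y)=\theta(y)\theta(x)^{-a}.\end{equation}

Let $\beta_1,\dots,\beta_c$ be a basis of the annihilator of $\ell(\Gamma)$ in $\Z_p^t$. This submodule is saturated, so the $\beta_i$ are independent modulo $p$. Choose $b_i\in\Z^t$ with $b_i\equiv\beta_i\bmod p^U$. Let $Y\subset\Phi_U$ be the zero scheme of the functions
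\[ f_i=g^{b_i}-1\in H^0(\Phi_U,J/J^U),\qquad i=1,\dots,c.\]

\emph{Step 2: proof of (1).}
Both $\GG$ and $\Phi$ are regular schemes. So $J$ is locally generated by a regular sequence, and there is an exact sequence of vector bundles
\[ 0\to\Oh_\Phi\xrightarrow{\,p\,}J/J^2\to\Oh_\Phi\otimes(\Lie\bar\GG/\Lie\Phi)^*\to0.\]
The image of $f_i$ in the last term is constant because $\Phi$ is proper. It equals the differential of $f_i$ at the origin. By \eqref{eq:g}, the restriction of $f_i$ to $x=0$, $y\in\Gm^t$ is $y^{b_i}-1$. Hence these differentials are linearly independent.

It follows that $\Qh=(J/J^2)/(f_1,\dots,f_c)$ is a vector bundle of rank $q$ and an iterated extension of copies of $\Oh_\Phi$. Moreover, local lifts of the $f_i$ are part of a regular sequence generating $J$. Thus
\[ J^j\Oh_Y/J^{j+1}\Oh_Y\cong\Sym^j\Qh\qquad(0\leq j<U).\]
There are at most $U^q$ monomials of degree less than $U$ in $q$ variables. So $\Oh_Y$ is an iterated extension of at most $U^q$ copies of $\Oh_\Phi$. This gives (1).

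\emph{Step 3: proof of (2).}
Write $\gamma=(\gamma_1,\gamma_2)$ and $\varphi_\gamma=(x,y)$. The components of $\theta(x)$ and $\theta(y)$ lie in $1+p\Z_p[[\zeta]]$. This group is a $\Z_p$-module on which $\log$ is injective. By the definition of $W$,
\[ \log\theta(y)-\alpha\log\theta(x)=\ell(\gamma_2)-\alpha\ell(\gamma_1).\]
The right hand side is annihilated by $\beta_i$, so $(\theta(y)\theta(x)^{-\alpha})^{\beta_i}=1$. Hence
\[ (\theta(y)\theta(x)^{-a})^{b_i}\equiv1\bmod p^U.\]
On $\hat\GG$, the section $s$ lies in the ideal generated by $J^U$ and the series $(\theta(y)\theta(x)^{-a})^{b_i}-1$. Pull-back by $\varphi_\gamma$ takes $J$ into $p\Z_p[[\zeta]]$. This gives (2).
\end{proof}

\subsection{Sections of small size}
Let $\Lh=\Oh(4\cdot0)^{\boxtimes z}$, a very ample line bundle on $A$. For a point $b$ of $A$, let $\tau_b$ be the translation by $b$ and
\[ \Lambda(b)=\tau_b^*\Lh\otimes\Lh^{-1}\otimes\Lh_b^{-1}.\]
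Under the identification of $A$ with its dual, $b\mapsto\Lambda(b)$ is multiplication by $\pm4$. This is bijective on $A^1(k)$. So the torsor $G\to A$ is given by line bundles $\Lambda_j=\Lambda(e_j)$ with $e_1,\dots,e_t\in A^1(k)$. We use the equivariant compactifications
\[ \XX_0=\PP(\Oh\oplus\Lambda_1)\times_A\dots\times_A\PP(\Oh\oplus\Lambda_t)\times(\PP^1)^t,\qquad \XX=\XX_0\times\XX_0\]
of $G^+$ and $\GG$. They have smooth models over $\Z_p$.

Let $\Mh_j$ be the tautological bundle on $\PP(\Oh\oplus\Lambda_j)$. The two boundary divisors are cut out by sections $y_{j0}$ of $\Mh_j$ and $y_{j1}$ of $\Mh_j\otimes\Lambda_j^{-1}$. They are disjoint, invariant under translation and numerically equivalent. Therefore
\begin{itemize}
\item $\Mh_j$ is trivial on $G^+$ and isomorphic to its translates;
\item $\Mh_j$ is nef and $c_1(\Mh_j)^2$ is numerically trivial.
\end{itemize}
Let $\Mh=\bigotimes_j\Mh_j$, and let $\Nh=\Oh(1,\dots,1)$ on $(\PP^1)^t$. For integers $D\geq1$ and $N\geq2$ we put $C=DN^2$ and
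\[ \Bh_0=\Lh^{2D}\otimes\Mh^{DN}\otimes\Nh^{C},\qquad \Bh=\Bh_0\boxtimes\Bh_0.\]
The bundle $\Bh_0$ is ample, because its three factors are nef and some positive combination of them is ample. From now on, implied constants depend only on Set-Up~\ref{setup} and on choices that are independent of $D$ and $N$. Only one monomial in the three factors contributes to the top self-intersection of $\Bh_0$. Also, $\Bh|_\Phi$ is the $D$-th power of a fixed ample bundle. Hence
\begin{equation}\label{eq:degree} (\Bh^d)\ll C^dN^{-4z-2t},\qquad h^0(\Phi,\Bh)\ll D^z.\end{equation}

Let $F\subset k$ be a number field over which all the data are defined, and let $v_0$ be its place given by $F\subset\Q_p$. We fix metrics on $\Lh,\Mh_j,\Nh$ which come from integral models at the finite places and are smooth at the infinite places. At $v_0$ we use the smooth models above. The bundles $\Lambda(b)$ and $\Bh$ get the induced metrics. A section over $F$ has \emph{size at most $h$} if its supremum norm is at most $1$ at all finite places and at most $e^h$ at all infinite places.

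\begin{lemma}\label{lem:sections}
There are $\gg C^dN^{-4z-2t}$ linearly independent sections of $\Bh$ of size $O(C)$.
\end{lemma}
\begin{proof}
We first show that for $m\in\{0,\dots,N\}^t$ the bundle $\Lh\otimes\Lambda^m$, where $\Lambda^m=\bigotimes\Lambda_j^{m_j}$, has a non-zero section of size $O(N^2)$. The theorem of the cube is an isomorphism of line bundles on $A^3$. It is an isometry outside a finite set $S$ of places, and has bounded distortion at the places of $S$. We include the infinite places in $S$. Applying it $O(N)$ times gives
\[ \Lh\otimes\Lambda^m\cong\Lh\otimes\Lambda(b)=\tau_b^*\Lh\otimes\Lh_b^{-1},\qquad b=\sum_jm_je_j,\]
isometrically outside $S$ and with distortion $e^{O(N)}$ in $S$. The metrised line $\Lh_b^{-1}$ has arithmetic degree $-h_\Lh(b)$, and $h_\Lh(b)=O(N^2)$. By Minkowski's theorem it has a non-zero element $\lambda$ with the following properties. It is integral outside $S$, small enough at the finite places of $S$ to compensate for the distortion, and of norm at most $e^{O(N^2)}$ at infinity. If $s_0$ is a fixed non-zero integral section of $\Lh$, then $\tau_b^*s_0\otimes\lambda$ is the required section.

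Every $m\in\{0,\dots,DN\}^t$ is a sum of $D$ such vectors. So $\Lh^D\otimes\Lambda^m$ has a non-zero section of size $O(C)$. We multiply it by the monomials of degree $D$ in $z+1$ fixed algebraically independent integral sections of $\Lh$. This gives $\gg D^z$ independent sections of $\Lh^{2D}\otimes\Lambda^m$. Next we multiply by $\prod_jy_{j1}^{m_j}y_{j0}^{DN-m_j}$ and by the monomial sections of $\Nh^C$, where the $y_{ji}$ and the coordinates on $\PP^1$ are scaled to be integral. Distinct monomials are independent over the function field of $A$. We obtain
\[ \gg D^z(DN)^tC^t=C^{z+2t}N^{-2z-t}\]
independent sections of $\Bh_0$ of size $O(C)$. Now take exterior products.
\end{proof}

Fix generators of $\Gamma^2$. Let $\Sigma$ be the set of their linear combinations with coefficients in $\{0,\dots,N\}$, and let $\Sigma(d)$ be the set of sums of $d$ elements of $\Sigma$. If a section has order $j$ along $W$ at $\gamma$, then its Taylor coefficients of degree $j$ are well-defined elements of the fibre $\Bh_\gamma$.

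\begin{lemma}\label{lem:liouville}
Let $s$ be a section of $\Bh$ of size $O(C)$, of finite order $j$ along $W$ at $\gamma\in\Sigma(d)$. Every non-zero Taylor coefficient $b$ of degree $j$ satisfies
\[ -\log\|b\|_{v_0}\ll C\log N+j\log(j+2).\]
\end{lemma}
\begin{proof}
Translation by a generator preserves $\Mh$, so it changes $h_\Mh$ by a bounded amount. Hence on both components of $\gamma$ we have $h_\Mh=O(N)$. We also have $h_\Lh=O(N^2)$ and $h_\Nh=O(\log N)$. Thus $h_\Bh(\gamma)=O(C\log N)$.

Outside a fixed finite set $S$ of places, $\XX$ has a smooth projective model on which the $\partial_i$ are vector fields. There $j!\,b$ is integral. Now let $v\in S$. As $\XX(F_v)$ is compact, there is a fixed polydisc on which the maps $\zeta\mapsto\exp(\sum\zeta_i\partial_i)\cdot x$ are analytic for all $x\in\XX(F_v)$. After shrinking it, the pull-backs of $\Lh,\Mh,\Nh$ have frames whose norms are bounded above and below, uniformly in $x$. Cauchy's inequality gives $\log\|b\|_v\leq O(C+j)$.

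Finally, the sum of the $\log\|b\|_v$ over all places, weighted by the local degrees, is $-[F:\Q]h_\Bh(\gamma)$. The claim follows.
\end{proof}

\subsection{Algebraic subgroups}
Let $H$ be a connected algebraic subgroup of $\GG_{\Qbar}=G^2\times\Ga^{2t}$. A semi-abelian variety and a vector group have no non-trivial common quotient. Hence $H=H_1\times H_2$ with $H_1\subset G^2$ and $H_2\subset\Ga^{2t}$. Put $G'=G^2/H_1$. We define $x',z',t'$ and $n(G')$ as before, using the image of $\Gamma^2$. Let $w$ be the dimension of the image of $W$ in $\Lie(\GG/H)$. Let $\mu$ be the minimum of $n/\dim$ over the non-zero quotients of $G_{\Qbar}$.

\begin{lemma}\label{lem:subgroups}
In this notation:
\begin{enumerate}
\item $n(G')\geq\mu\dim G'$;
\item $\dim(\GG/H)-w\leq\frac12\dim G'$;
\item the closure of $H$ in $\XX$ satisfies $(\Bh^d)/\deg_\Bh H\ll C^{\dim(\GG/H)}N^{-2z'-t'}$, uniformly in $H$.
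\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $G_1'$ be the image of $G\times0$ in $G'$ and $G_2'=G'/G_1'$. Both are quotients of $G$. The abelian and toric dimensions are additive. The rank of the image of $\Gamma^2$ is at least the sum of the ranks of $\Gamma\times0$ in $G_1'$ and of $0\times\Gamma$ in $G_2'$. So $n(G')\geq n(G_1')+n(G_2')\geq\mu\dim G'$.

(2) We have $W+\Lie G^2=\Lie\GG$, and $W\cap\Lie G^2$ is the graph $W_\alpha$ of the scalar $\alpha$ on $\Lie G$. So the left hand side is at most the codimension of the image of $W_\alpha$ in $\Lie G'$.

Up to isogeny, the map $G^2\to G'$ is given on the toric parts and on the abelian parts by integer matrices. Here we use $\operatorname{End}(E_{\Qbar})=\Z$. Write either matrix in blocks as $(M_1\ M_2)$. The matrices $M_1+\alpha M_2$ and $M_1+\bar\alpha M_2$ are Galois conjugate, so they have the same rank. As $\alpha\neq\bar\alpha$, their images together span the image of $(M_1\ M_2)$. Hence the image of $W_\alpha$ meets the toric part of $\Lie G'$ in dimension at least $t'/2$. Its projection to the abelian part has dimension at least $z'/2$.

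(3) Let $z_H,t_H,a_H$ be the abelian, toric and additive dimensions of $H$. We write $\Lh,\Mh,\Nh$ also for their exterior squares. They are nef, so
\[ \deg_\Bh H\geq D^{z_H}(DN)^{t_H}C^{a_H}\,(\Lh^{z_H}\Mh^{t_H}\Nh^{a_H}\cdot\overline H).\]
A general fibre of $\overline H$ over its image in $A^2$ is a union of translates of the closure of a group $\Gm^{t_H}\times\Ga^{a_H}$ in $(\PP^1)^{2t}\times(\PP^1)^{2t}$. The class $\Mh^{t_H}\Nh^{a_H}$ has positive degree on it. By the projection formula, the intersection number above is a positive integer. Now use \eqref{eq:degree}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subgroup}]
Assume that $\mu>(z+t)/c$. Choose real numbers $\eta$ and $\varepsilon>0$ with
\[ \eta<2\mu,\qquad c\eta>2(z+t)+2q\varepsilon.\]
Then $\eta>2$ because $c\leq t$. For large $N$ we put
\[ D=\lceil N^{\eta-2}\rceil,\qquad C=DN^2\asymp N^\eta,\qquad T=\lceil CN^\varepsilon\rceil,\qquad U=\lceil CN^{2\varepsilon}\rceil.\]

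Consider the linear combinations of the sections of Lemma~\ref{lem:sections} with integer coefficients in $[0,e^C]$. They are integral at $v_0$, and the logarithm of their number is $\gg C^{d+1}N^{-4z-2t}$. Let $Y$ be as in Proposition~\ref{prop:frob}. By \eqref{eq:degree},
\[ \log|H^0(Y,\Bh)|\ll U^qD^z\ll C^{d+1-c}N^{2q\varepsilon-2z}.\]
The quotient of the two bounds is $C^cN^{-2(z+t)-2q\varepsilon}$, which tends to infinity. So two of the combinations agree on $Y$. Their difference is a non-zero section $s$ of size $O(C)$ which vanishes on $Y$.

Suppose that $s$ has order $j\leq dT$ along $W$ at some $\gamma\in\Sigma(d)$. By Proposition~\ref{prop:frob}, its Taylor coefficients have norm at most $p^{-U}$ at $v_0$. Lemma~\ref{lem:liouville} gives $U\ll CN^\varepsilon\log N$, which is false for large $N$. Hence $s$ has order greater than $dT$ at every point of $\Sigma(d)$.

The zero estimate, Proposition~\ref{prop:zero}, now yields a connected subgroup $H\neq\GG$ with
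\[ T^wN^{x'}\deg_\Bh H\ll(\Bh^d).\]
By parts (3) and (2) of Lemma~\ref{lem:subgroups},
\[ N^{\varepsilon w+n(G')}\ll C^{\dim(\GG/H)-w}\ll N^{\frac\eta2\dim G'},\]
with constants independent of $H$. If $G'\neq0$, this contradicts part (1) for large $N$, because $\eta<2\mu$. If $G'=0$, then $w=\dim(\GG/H)\geq1$ by part (2). We get $N^\varepsilon\ll1$, again a contradiction.
\end{proof}

\begin{rem}
The architecture of this proof is that of \cite{Wa}. The factor $\Ga^t$ is the usual device for allowing algebraic summands, as in Roy's strong six exponentials theorem \cite{Roy}. The gain comes from Proposition~\ref{prop:frob}. Counting power series on the formal subgroup at the origin would give $U^{q+z}$ conditions instead of $U^qD^z$, and $U/D$ is larger than $N^2$.
\end{rem}

\section{Relations between heights}\label{sec:relations}

We now translate Theorem~\ref{thm:subgroup} into statements on the pairing $[\ ,\ ]$ on $V=E(k)\otimes\Q$.

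A finite dimensional subspace $Y\subset V^z$ defines an admissible extension $G_Y$ of $E^z$, after choosing a basis of $Y$ in $A^1(k)$. The rational character space of its torus is $Y$. Put $Z=\Q^z$. We regard points of $A$ as elements of $Z\otimes V$, and extension classes as elements of $Z^*\otimes V$.

\begin{lemma}\label{lem:quotient}
Let $G'$ be a non-zero quotient of $G_Y$ over $\Qbar$. Its abelian part corresponds to a non-zero quotient $Z'$ of $Z$, and its toric dimension satisfies
\[ t'\leq\dim\bigl(Y\cap(Z'^*\otimes V)\bigr).\]
\end{lemma}
\begin{proof}
Up to isogeny, quotients of $E^z$ correspond to quotients $Z'$ of $Z$. The characters of the torus of $G'$ inject into $Y$. Their extension classes are pulled back from the abelian part of $G'$, so they lie in $Z'^*\otimes V$. In particular, $Z'=0$ would force $G'=0$.
\end{proof}

\subsection{Ranks of matrices}

\begin{thm}\label{thm:rank}
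Let $P_1,\dots,P_r$ and $Q_1,\dots,Q_s$ be two linearly independent families in $V$, with $r,s\geq1$. Let $M$ be a matrix over $\Q_p$ such that $M_{ij}$ represents $[P_i,Q_j]$. Then
\[ \rk M\geq\frac{rs-1}{r+s+2}.\]
\end{thm}
\begin{proof}
We may assume that $\rk M<s$ and that all points lie in $E^1(k)$. Let $G$ be the extension of $E$ with class $(Q_1,\dots,Q_s)$. Lemma~\ref{lem:lift} gives points $R_i$ above multiples of the $P_i$ such that $\ell(R_i)$ is a non-zero multiple of the $i$-th row of $M$. Let $\Gamma$ be the group they generate. Then $c=s-\rk M$.

By Lemma~\ref{lem:quotient}, every non-zero quotient of $G$ has $z'=1$, and hence $x'=r$. For the quotient of Theorem~\ref{thm:subgroup} we get
\[ \frac{r+2+s}{1+s}\leq\frac{r+2+t'}{1+t'}\leq\frac{1+s}{s-\rk M}.\]
Solving for $\rk M$ gives the claim.
\end{proof}

\begin{cor}\label{cor:orth}
For $0\neq Q\in V$, the kernels of $[\,\cdot\,,Q]$ and of $[Q,\,\cdot\,]$ on $V$ have dimension at most $1$.
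\end{cor}
\begin{proof}
Otherwise we could take $M=0$ with $(r,s)=(2,1)$ or $(1,2)$.
\end{proof}

\begin{rem}\label{rem:limit}
For $r=s=1$ the bound is exactly $0$. This case is to Theorem~\ref{thm:rank} what the four exponentials problem is to the six exponentials theorem. It contains Schneider's conjecture in rank one, and our method does not reach it.
\end{rem}

\subsection{The dimension of the space of heights}
Let $X\subset Z\otimes V$ and $Y\subset Z^*\otimes V$ be finite dimensional subspaces with $[X,Y]=0$. The triple $(X,Z,Y^*)$ is a representation of a quiver with three vertices, one for each weight of a $1$-motive, as in \cite[Section~6]{HK}. The orthogonality is a set of relations between its paths of length two. The subgroup theorem restricts the dimension vectors of such representations.

\begin{prop}\label{prop:quiver}
Let $\lambda>0$. Assume that for every quotient $Z'$ of $Z$, the image of $X$ in $Z'\otimes V$ has dimension at least $\lambda\dim Z'$. Then $\lambda\dim Y\leq\dim Z$.
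\end{prop}
\begin{proof}
We may assume that $Y\neq0$. Choose a non-zero quotient $Z'$ for which
\[ \kappa=\dim\bigl(Y\cap(Z'^*\otimes V)\bigr)/\dim Z'\]
is maximal. It suffices to show $\kappa\lambda\leq1$. We replace $Z$ by $Z'$, the space $X$ by its image and $Y$ by the intersection. This preserves the hypotheses and the maximality of $\kappa$. Now $G=G_Y$ has $t=\kappa z$.

By Lemma~\ref{lem:lift}, multiples of a basis of $X$ lift to points on which $\ell$ vanishes. They generate a group $\Gamma$ with $c=t$. Every non-zero quotient of $G$ has $x'\geq\lambda z'$ by assumption, and $t'\leq\kappa z'$ by Lemma~\ref{lem:quotient}. Theorem~\ref{thm:subgroup} gives
\[ 1+\frac{\lambda+1}{1+\kappa}\leq1+\frac{x'+z'}{z'+t'}\leq\frac{z+t}{t}=1+\frac1\kappa.\]
This is equivalent to $\kappa\lambda\leq1$.
\end{proof}

\begin{thm}\label{thm:dim}
Let $P_1,\dots,P_r\in V$ be linearly independent, with $r\geq2$. Then the elements $[P_i,P_j]$ span a $\Q$-vector space of dimension $m\geq r^2/4$.
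\end{thm}
\begin{proof}
Let $V_0$ be the span of the $P_i$ and $Z=\Q^r$. Let $X\subset Z\otimes V_0$ be spanned by
\[ (P_1,P_2,\dots,P_r)\quad\text{and}\quad(P_1,2P_2,\dots,rP_r).\]
Viewed as $r\times r$ matrices, the first generator is invertible, and all non-zero elements of $X$ have rank at least $r-1$. So the image of $X$ in $Z'\otimes V$ is non-zero if $\dim Z'=1$, and has dimension $2$ if $\dim Z'\geq2$. Hence we can take $\lambda=2/r$.

Let $Y$ be the orthogonal complement of $X$ in $Z^*\otimes V_0$. It is defined by $2m$ linear equations over $\Q$. Proposition~\ref{prop:quiver} gives $r^2-2m\leq\dim Y\leq r^2/2$.
\end{proof}

\begin{proof}[Proof of the Theorem of the introduction]
Combine Lemma~\ref{lem:compare} with Corollary~\ref{cor:orth} for (1), and with Theorem~\ref{thm:dim} for (2).
\end{proof}

\section{Cyclotomic heights}\label{sec:cyc}

From now on $E$ is defined over $\Q$. In this section $K=\Q$ and $h_p(P)=\langle P,P\rangle$. The next result contains Corollary~B.

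\begin{thm}\label{thm:cyc}
Let $r\geq1$ be the rank of $E(\Q)$. The non-zero $P\in E(\Q)\otimes\Q$ with $h_p(P)\in\LL$ lie on at most $2^{r-1}$ lines.
\end{thm}
\begin{proof}
Choose a $\Q$-basis of the span of the values of $[\ ,\ ]$ on $E(\Q)\otimes\Q$. The coordinates of $[P,P]$ are quadratic forms with rational coefficients. They define a closed subscheme $S\subset\PP^{r-1}_\Q$, whose rational points are the lines in question.

By Lemma~\ref{lem:compare}, the pairing is symmetric on $E(\Q)\otimes\Q$. So the tangent space of the affine cone over $S$ at a rational point $P\neq0$ is the kernel of $[\,\cdot\,,P]$. By Corollary~\ref{cor:orth}, this is the line through $P$. Hence all rational points of $S$ are isolated points of $S$. By B\'ezout's theorem, an intersection of quadrics in $\PP^{r-1}$ has at most $2^{r-1}$ isolated points.
\end{proof}

\begin{rem}
Let $P$ be a point to which the formula at the start of the introduction applies, and which lies outside these lines. Then $\sigma_p(P)$ is transcendental as well, since $\LL$ contains $\log k^\times$.
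\end{rem}

\begin{ex}
The curve $y^2+y=x^3+x^2-2x$ of conductor $389$ has the independent points $P=(0,0)$ and $Q=(1,0)$. For every odd prime of good ordinary reduction, at least one of $h_p(P)$, $h_p(Q)$, $h_p(P+Q)$ is transcendental. In particular, there is no such prime at which the height vanishes identically.
\end{ex}

\section{Heights over imaginary quadratic fields}\label{sec:imag}

Let $K$ be an imaginary quadratic field in which $p$ splits, so that $K\subset k$. Let $\iota$ be its non-trivial automorphism, and let $V_K^\pm\subset V$ be the eigenspaces of $\iota$ on $E(K)\otimes\Q$. They have dimensions $r^\pm$. Let $\rho$ be as in Lemma~\ref{lem:compare}. The cyclotomic and anticyclotomic characters are $\rho+\rho\circ\iota$ and $\rho-\rho\circ\iota$. The $\Z_p$-extensions of $K$ correspond to the lines in their span.

We have $\langle P,Q\rangle_{\rho\circ\iota}=\langle\iota P,\iota Q\rangle$. For eigenvectors $P,Q$ this gives
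\begin{equation}\label{eq:signs}
\bigl(\langle P,Q\rangle_\cyc,\langle P,Q\rangle_\anti\bigr)=
\begin{cases}(2\langle P,Q\rangle,\,0)&\text{if the signs agree},\\(0,\,2\langle P,Q\rangle)&\text{if the signs differ}.\end{cases}
\end{equation}
For different fields $K$, the Galois group of $\Q$ acts on the spaces $V_K^-$ through different characters. So their sum in $V$ is direct.

The three theorems below make up Corollary~A.

\subsection{The two-variable regulator}

\begin{thm}
If the signature is $(1,1)$, then $R_p(E,K)\neq0$. More precisely, the anticyclotomic pairing or the cyclotomic pairing on $E(K)\otimes\Q_p$ is non-degenerate. At most two $\Z_p$-extensions of $K$ have a degenerate pairing.
\end{thm}
\begin{proof}
Let $P$ and $Q$ span $V_K^+$ and $V_K^-$. In this basis, \eqref{eq:signs} gives
\[ R_p(E,K)=4\langle P,P\rangle\langle Q,Q\rangle\,u^2-4\langle P,Q\rangle^2\,v^2.\]
If both coefficients vanish, then $\langle P,Q\rangle=0$ and one of $P,Q$ is orthogonal to itself. This point is then orthogonal to a plane, contradicting Corollary~\ref{cor:orth}. Finally, a non-zero binary quadratic form vanishes on at most two lines.
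\end{proof}

\subsection{The anticyclotomic pairing}

\begin{thm}\label{thm:anti}
Let $s=\min(r^+,r^-)\geq1$ and $r=\max(r^+,r^-)$.
\begin{enumerate}
\item If $r\geq s(s+1)$, then the anticyclotomic pairing has rank $2s$. This covers $s=1$, $r\geq2$.
\item For given $E$ and $p$, there is at most one field $K$ of signature $(1,1)$ for which the anticyclotomic pairing is degenerate.
\end{enumerate}
\end{thm}
\begin{proof}
By \eqref{eq:signs}, the rank is twice the rank of the matrix $M$ of $\langle\ ,\ \rangle$ on $V_K^+\times V_K^-$. If $r\geq s(s+1)$, then $rs-1>(s-1)(r+s+2)$. So $\rk M=s$ by Theorem~\ref{thm:rank}.

For (2), let $P$ span $E(\Q)\otimes\Q$. If the pairing is degenerate for $K$, then $[P,V_K^-]=0$ by Lemma~\ref{lem:compare}. Two such fields would contradict Corollary~\ref{cor:orth}.
\end{proof}

\begin{thm}
Let $E(\Q)$ have rank $2$. For every $K$ of signature $(2,1)$, the kernel of the anticyclotomic pairing on $E(K)\otimes\Q_p$ is a line $L_K\subset E(\Q)\otimes\Q_p$. The map $K\mapsto L_K$ is at most five-to-one.
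\end{thm}
\begin{proof}
Let $Q_K$ span $V_K^-$. By Theorem~\ref{thm:anti}, the linear form $\langle\,\cdot\,,Q_K\rangle$ on $E(\Q)\otimes\Q_p$ is non-zero. By \eqref{eq:signs}, its kernel is the kernel of the anticyclotomic pairing.

Suppose that $K_1,\dots,K_n$ give the same line. Let $P_1,P_2$ be a basis of $E(\Q)\otimes\Q$. Form the matrix with entries $\langle P_i,Q_{K_j}\rangle$, where the $j$-th column is computed over $K_j$. It has rank $1$, and its entries represent $[P_i,Q_{K_j}]$ by Lemma~\ref{lem:compare}. Theorem~\ref{thm:rank} gives $2n-1\leq n+4$, that is, $n\leq5$.
\end{proof}

\appendix
\section{The zero estimate}

The following is Philippon's zero estimate \cite{Ph}, stated for line bundles as in the work of Nakamaye \cite{Na}. It matters to us that no constant depends on the line bundle, so we give the proof. The last step follows Ein--Lazarsfeld \cite{EL}.

Let $\GG$ be a connected commutative algebraic group of dimension $d\geq1$ over $\Qbar$, with a smooth projective equivariant compactification $\XX$. Let $\Bh$ be an ample line bundle on $\XX$ and $W\subset\Lie\GG$ a subspace. Let $\Sigma\subset\GG(\Qbar)$ be a finite set containing $0$, and let $\Sigma(j)$ be the set of sums of $j$ of its elements.

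\begin{prop}\label{prop:zero}
Assume that $0\neq s\in H^0(\XX,\Bh)$ has order greater than $dT$ along $W$ at all points of $\Sigma(d)$. Then there is a connected algebraic subgroup $H\neq\GG$ with
\[ \binom{T+w}{w}\cdot|(\Sigma+H)/H|\cdot\deg_\Bh H\leq(\Bh^d),\]
where $w$ is the dimension of the image of $W$ in $\Lie(\GG/H)$.
\end{prop}
\begin{proof}
\emph{Step 1: the subgroup.}
For $0\leq j\leq d$, let $S_j$ be the closed set of $x\in\GG$ such that $s$ has order greater than $jT$ at all points of $x+\Sigma(j)$. These sets decrease, $S_0\neq\GG$ and $0\in S_d$. So $\dim S_j=\dim S_{j+1}$ for some $j<d$. Let $Z$ be a component of $S_{j+1}$ of this dimension. Let $H\neq\GG$ be the identity component of its stabiliser.

Let $I\subset\Oh_\XX$ be the ideal generated by the derivatives along $W$ of order at most $jT$ of the translates $\tau_y^*s$, for $y\in Z+\Sigma(j)$. Finitely many $y$ suffice. The zero set of $I$ in $\GG$ is $\{g : g+Z\subset S_j\}$. For such $g$, the set $g+Z$ is a component of $S_j$. So the zero set is a finite union of cosets of $H$.

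\emph{Step 2: multiplicities.}
For $g\in\Sigma+H$ and $y$ as above, we have $g+y\in S_{j+1}+\Sigma(j+1)$. Hence all local sections of $I$ have order greater than $T$ along $W$ on $\Sigma+H$. Let $(R,\mathfrak m)$ be the local ring at the generic point of a coset in $\Sigma+H$. Let $J_i\subset R$ be the ideal of functions of order at least $i$ along $W$ on this coset. Then $IR\subset J_{T+1}$ and $\mathfrak mJ_i\subset J_{i+1}$. Choose $u_1,\dots,u_w\in\mathfrak m$ whose differentials are independent on $W$. Their monomials of degree $i$ are linearly independent in $J_i/J_{i+1}$. So $R/IR$ has length at least $\binom{T+w}{w}$. As $R$ is regular, the Samuel multiplicity of $IR$ is at least this length.

\emph{Step 3: degrees.}
The elements of $W$ extend to vector fields on $\XX$. The jet of $\tau_y^*s$ along $W$ is a section of a vector bundle which is an iterated extension of copies of $\tau_y^*\Bh$. Moreover, $\tau_y^*\Bh$ is numerically equivalent to $\Bh$. So $I\otimes\Bh$ is a quotient of an iterated extension of numerically trivial line bundles, and such an extension is nef. Let $\Delta$ be the exceptional divisor on the blow-up of $I$. Then $\Bh'=\Bh-\Delta$ is nef. With $e=\operatorname{codim}H$, we get
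\[ (\Bh^d)\geq(\Bh^d)-(\Bh^{d-e}\Bh'^e)=\sum_{i=0}^{e-1}(\Delta\,\Bh^{d-1-i}\Bh'^i)\geq(\Delta\,\Bh^{d-e}\Bh'^{e-1}).\]
Every component of $\Delta$ contributes a non-negative amount to the last number. By \cite[\S4.3]{Fulton}, the components dominating a given coset of $H$ contribute its Samuel multiplicity times its degree. All cosets have degree $\deg_\Bh H$. Step 2 completes the proof.
\end{proof}

\end{document}
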